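\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\JJ}{\mathcal J}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open problem}
\numberwithin{equation}{section}

\begin{document}

\title[Fermi curves of planar periodic operators]
{Fermi curves of planar periodic Schr\"odinger operators:
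convexity and number of tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35J10, 35P15, 35B10, 81Q10}

\begin{abstract}
We study the operator $-\Delta+V$ in $\R^2$ for an arbitrary real, bounded, and doubly periodic potential. We show that its Fermi curve is a single analytic oval of positive curvature at every energy between the bottom of the spectrum and the lowest antiperiodic eigenvalue. The range is optimal for each potential. Positive curvature is a standard hypothesis in the scattering theory of periodic media and in the theory of interacting fermions. As far as we know, it had been verified only in perturbative or separable situations.

The result follows from a sharp bound which holds up to the top of the first band: the number of tangents to the Fermi curve with a given direction is at most twice the number of periodic and antiperiodic eigenvalues below the energy. To prove it, we count the tangents of the complex Fermi curve and use the Moutard transformation to show that all the others are carried by real ovals.
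\end{abstract}

\maketitle

\section{Introduction}

\subsection{A convexity result for the first band}

For Hill's operator $-d^2/dx^2+V$ on the line, the first band function increases strictly from the lowest periodic eigenvalue to the lowest antiperiodic one. At each energy in between, exactly one Bloch wave travels to the right and one to the left. The reason is that the solutions of a second order ODE form a space of dimension two.

One may ask what is left of this picture in the plane, where the space of solutions is infinite dimensional. Let $\Gamma\subset\R^2$ be a lattice, $\T:=\R^2/\Gamma$, and
$$\Gamma^*:=\{g\in\R^2:\ g\cdot\gamma\in2\pi\Z\text{ for all }\gamma\in\Gamma\}.$$
Given a real potential $V\in L^\infty(\T)$ and $k\in\R^2/\Gamma^*$, we denote by $\lambda_1(k)\leq\lambda_2(k)\leq\cdots$ the eigenvalues of $-\Delta+V$ acting on \emph{$k$-Bloch functions}, that is, on functions such that
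$$u(x+\gamma)=e^{ik\cdot\gamma}u(x)\qquad\text{for all }\gamma\in\Gamma.$$
The \emph{Fermi curve} at energy $E$ is
$$F_E:=\{k\in\R^2/\Gamma^*:\ \lambda_j(k)=E\text{ for some }j\}.$$
Its normal vector $\nabla\lambda_j(k)$ is the velocity of the corresponding Bloch wave; see \cite{Ku} for background.

The four points of $\frac12\Gamma^*/\Gamma^*$ will be called \emph{half-periods}. The origin corresponds to the periodic problem, and the other three to antiperiodic problems. We set
$$E_0:=\lambda_1(0)\qquad\text{and}\qquad
E_*:=\min\{\lambda_1(b):\ b\neq0\text{ is a half-period}\}.$$
The number $E_0$ is the bottom of the spectrum, and $E_0<E_*$.

Several theories start from the assumption that $F_E$ is a regular curve of positive curvature. This is the case of the $L^p$ limiting absorption principle of Mandel \cite{Ma}, and of the works on interacting fermions by Feldman, Salmhofer, and Trubowitz \cite{FST} and by Benfatto, Giuliani, and Mastropietro \cite{BGM}. The problem is then to know for which potentials and energies the assumption holds.

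Let us recall what is available. Kirsch and Simon \cite{KS} proved that the minimum of $\lambda_1$ is nondegenerate. Hence $F_E$ is convex if $E$ is close enough to $E_0$, and this is the regime in which Murata and Tsuchida \cite{MT} obtained the asymptotics of the outgoing Green function. Mandel \cite{Ma} checked the assumption for separable potentials $V_1(x_1)+V_2(x_2)$ which are close to a constant. For potentials which are even in each variable, Helffer and Hoffmann-Ostenhof \cite{HH} established simplicity and monotonicity properties of $\lambda_1$. Without any symmetry, Filonov and Kachkovskiy \cite{FK} showed that the global extrema of planar band functions are isolated. These last two works do not address curvature.

Our first result gives the answer in the whole interval $(E_0,E_*)$, with no assumption of size, symmetry, or smoothness on the bounded potential.

\begin{theorem}\label{thm:convex}
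Let $V\in L^\infty(\T)$ be real and let $E_0<E<E_*$. Then:
\begin{itemize}
\item[$(a)$] $\lambda_2>E$ everywhere, and $\nabla\lambda_1\neq0$ on $F_E$.
\item[$(b)$] The set $\{k\in\R^2:\lambda_1(k)<E\}$ is the union of the $\Gamma^*$-translates of a bounded convex domain $\Omega_E=-\Omega_E$. The translates have disjoint closures, and $\partial\Omega_E$ is a real analytic curve whose curvature is positive at every point.
\item[$(c)$] The map $\nabla\lambda_1/|\nabla\lambda_1|$ is a diffeomorphism from $F_E$ onto $\Sph^1$. Thus, exactly one Bloch wave of energy $E$ travels in each direction.
\end{itemize}
\end{theorem}

For no potential can the interval be enlarged. Indeed, if $\lambda_1(b)=E_*$ at a half-period $b$, then either this eigenvalue is multiple or $\nabla\lambda_1(b)=0$, because $\lambda_1(b+k)=\lambda_1(b-k)$. In Appendix~\ref{app} we will see that inflection points may appear immediately above $E_*$, and that the analogous statement is false for lattice operators whose bonds cross.

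\subsection{The number of tangents below the top of the first band}

Theorem~\ref{thm:convex} is the first case of a more general bound. Let
$$n(E):=\sum_{b}\#\{j:\ \lambda_j(b)<E\},$$
where the sum runs over the four half-periods.

We call a point of $F_E$ \emph{regular} if $E=\lambda_j(k)$ is a simple eigenvalue and $\nabla\lambda_j(k)\neq0$, and \emph{singular} otherwise. Given $e\in\Sph^1$, the \emph{$e$-tangency points} of $F_E$ are the regular points where the curve is tangent to $e$, together with all the singular points. Their multiplicity is defined in Section~\ref{s:count}. It equals one at regular points of nonzero curvature, and it is at least two in all other cases.

\begin{theorem}\label{thm:count}
Let $V\in L^\infty(\T)$ be real, $E<\max\lambda_1$, and $e\in\Sph^1$. Then, the $e$-tangency points of $F_E$ which are not half-periods have total multiplicity at most $2n(E)$.
\end{theorem}

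The count includes all the bands that overlap with the first one. The bound is attained for $V=0$; see Appendix~\ref{app}. Our proof does not apply at higher energies.

\begin{problem}
Does the bound of Theorem~\ref{thm:count} fail for some potential and some energy above $\max\lambda_1$?
\end{problem}

The proof takes place on the complex Fermi curve, where $k$ is allowed to lie in $\C^2$. In a suitable large region, the number of complex tangency points does not depend on the potential. The points with real Floquet multipliers $e^{ik\cdot\gamma}$ form ovals, and each oval carries at least two tangency points. We deform the zero potential into $V-E$ and show that at most $n(E)$ ovals are lost on the way. This leaves at most $2n(E)$ tangency points for the rest of the curve, and in particular for $F_E$.

The idea of exhausting the tangents of a complex curve by those of its real ovals comes from Mikhalkin's study of the logarithmic Gauss map of Harnack curves \cite{Mi}. Such curves arise as spectral curves of dimer models (Kenyon, Okounkov, and Sheffield \cite{KOS}) and of massive Laplacians on planar graphs (Boutillier, de Tili\`ere, and Raschel \cite{BTR}). The latter correspond to energies below the spectrum, where $F_E$ is empty. For Schr\"odinger operators, the structure of complex Fermi curves was described by Krichever \cite{Kr} and by Feldman, Kn\"orrer, and Trubowitz \cite{FKT}. We need only a simple part of their analysis at infinity, and we include its proof.

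The main point is to prevent ovals from merging or disappearing when the energy is inside the spectrum. This is done in Proposition~\ref{prop:flux}, which states that the flux between two real Floquet solutions with reciprocal multipliers cannot vanish. Its proof uses the classical Moutard transformation \cite{Mo} in its twice iterated form \cite{AN}. Taimanov and Tsarev \cite{TT} used the constant of integration in this transformation to construct potentials which blow up. Here, a blow-up of this kind produces a negative eigenvalue.

\subsection{Operators in divergence form}

Our results concern one energy at a time. For this reason, they extend to the equations of acoustic and photonic crystals.

\begin{corollary}\label{cor:div}
Let $A$ be a smooth field of real, symmetric, and positive definite $2\times2$ matrices on $\T$. Let $V$ and $\varrho$ be real functions in $L^\infty(\T)$, with $\operatorname{ess\,inf}\varrho>0$. Define $\lambda_1$, $E_0$, and $E_*$ as above for the problem
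$$-\operatorname{div}(A\nabla u)+Vu=\lambda\varrho u.$$
Then, statement $(b)$ of Theorem~\ref{thm:convex} holds for every $E\in(E_0,E_*)$.
\end{corollary}

\subsection*{Plan of the paper}
\begin{itemize}
\item In Section~\ref{s:count} we count the tangency points of the complex Fermi curve.
\item In Section~\ref{s:flux} we prove that the flux of real Floquet solutions does not vanish.
\item In Section~\ref{s:ovals} we bound the number of real ovals from below.
\item In Section~\ref{s:proofs} we prove Theorems~\ref{thm:convex} and \ref{thm:count} and Corollary~\ref{cor:div}.
\item In Appendix~\ref{app} we give examples concerning optimality.
\end{itemize}

\section{Tangency points of the complex Fermi curve}\label{s:count}

From now on we absorb the energy into the potential, and think of $W$ as $V-E$. For a real $W\in L^\infty(\T)$ and $k\in\C^2$, let
$$H_W(k):=(-i\nabla+k)\cdot(-i\nabla+k)+W:\ H^2(\T)\to L^2(\T).$$
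This is a holomorphic family of Fredholm operators of index zero. Translating $k$ by an element of $\Gamma^*$ amounts to a unitary conjugation. The \emph{complex Fermi curve} is
$$\Sigma_W:=\{k\in\C^2/\Gamma^*:\ H_W(k)\text{ is not invertible}\}.$$
Thus, $F_E$ is the part of $\Sigma_{V-E}$ where $\im k=0$.

Near a point $k_0$, the curve has a scalar equation. Split both $H^2(\T)$ and $L^2(\T)$ into a finite dimensional summand and a closed complement, in such a way that the block $H_{22}$ between the complements is invertible at $k_0$. The Schur complement
$$M:=H_{11}-H_{12}H_{22}^{-1}H_{21}$$
is a square matrix, holomorphic in $k$ and continuous in $W$. We call $f:=\det M$, or its product with a nonvanishing holomorphic function, a \emph{local determinant}. Its zero set is $\Sigma_W$.

This notion does not depend on the splittings. Indeed, let $\OO$ be the ring of holomorphic germs at $k_0$. The matrix $M$ presents the cokernel of $H_W$ acting on germs of holomorphic vector functions, and thus $f$ generates the Fitting ideal of this $\OO$-module.

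Two choices will be useful. First, if $0$ is an algebraically simple eigenvalue of $H_W(k_0)$, then its analytic continuation is a local determinant. Second, we may take the kernels of $H_W(k_0)$ and of its adjoint as finite dimensional summands, with orthogonal complements. In that case $M(k_0)=0$, and the first derivatives of $M$ at $k_0$ are the compressions of those of $H_W$ to these kernels.

\begin{definition}
Let $e\in\Sph^1\subset\R^2$. We say that $k_0$ is an \emph{$e$-tangency point} of $\Sigma_W$ if $f(k_0)=\partial_ef(k_0)=0$. Its \emph{multiplicity} is $\dim\OO/(f,\partial_ef)$.
\end{definition}

The ideal $(f,\partial_ef)$ is the same for all local determinants. The multiplicity is one if and only if $df$ and $d(\partial_ef)$ are independent at $k_0$, that is, if and only if $df\neq0$ and $\partial_e^2f\neq0$ there. Note also that $df(k_0)=0$ whenever $\dim\ker H_W(k_0)\geq2$. This justifies the description given in the Introduction. Since $H_W(-k)$ is the transpose of $H_W(k)$, the tangency points and their multiplicities are invariant under $k\mapsto-k$.

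We will use two standard facts; see \cite{Ch}. A compact analytic subset of an open set of $\C^2$ is finite. Moreover, under a small perturbation, an isolated common zero of two holomorphic functions of two variables splits into nearby zeros with the same total multiplicity (Rouch\'e's theorem).

We identify $\Gamma^*$ with a lattice in $\C$, with basis $g_1,g_2$, and use the coordinates
$$\zeta:=k_1+ik_2,\qquad\omega:=k_1-ik_2.$$
In the Fourier basis, $H_0(k)$ is diagonal with entries
$$\mu_g=(\zeta+g)(\omega+\bar g),\qquad g\in\Gamma^*.$$
The number $\nu:=\zeta-\bar\omega=2i(\im k_1+i\im k_2)$ is a real linear coordinate for $\im k$. For $N\geq1$, we define the parallelogram
$$D_N:=\{\im k:\ \nu=s_1g_1+s_2g_2\text{ with }|s_1|,|s_2|<N+\tfrac12\}\subset\R^2.$$

\begin{proposition}\label{prop:total}
Given $K>0$, the following holds for all $N$ large enough, all $\|W\|_\infty\leq K$, and all $e\in\Sph^1$.
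\begin{itemize}
\item[$(i)$] No $e$-tangency point of $\Sigma_W$ satisfies $\im k\in\partial D_N$.
\item[$(ii)$] Those with $\im k\in D_N$ are finitely many, and have total multiplicity $2(2N+1)^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $r>0$, depending only on the basis, such that $|g|\geq4r$ for $g\in\Gamma^*\setminus\{0\}$ and $\dist(\nu,\Gamma^*)\geq4r$ on $\partial D_N$ for every $N$. Take $N$ so large that $|\nu|>8K/r$ on $\partial D_N$.

Let $k\in\Sigma_W$ with $\im k\in\partial D_N$. One of $\zeta$ and $\bar\omega$ is at distance at least $2r$ from $\Gamma^*$. The two cases being symmetric, assume that it is $\bar\omega$. For each $g$, the larger of $|\zeta+g|$ and $|\bar\omega+g|$ is at least $|\nu|/2$. If we had $\dist(\zeta,\Gamma^*)\geq r$, then $|\mu_g|\geq r|\nu|/2>K$ for all $g$, and $H_W(k)$ would be invertible. Hence, after a translation by $\Gamma^*$, we have $|\zeta|<r$.

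Let $(\zeta',\omega')$ range over the polydisc of radius $r$ centered at $(\zeta,\omega)$. There,
$$|\omega'|\geq|\nu|/2\qquad\text{and}\qquad|\mu_g|\geq r|\nu|/4\geq2K\quad\text{for all }g\neq0.$$
Split off the constant functions. Then $\|H_{22}^{-1}\|_{L^2\to L^2}\leq1/K$, and the Schur complement is $\zeta'\omega'+h$ with $|h|\leq2K$. Therefore $f=\zeta'+h/\omega'$ is a local determinant, and $|h/\omega'|\leq4K/|\nu|$. Since $\partial_e=(e_1+ie_2)\partial_\zeta+(e_1-ie_2)\partial_\omega$, Cauchy's estimates give
$$|\partial_ef(k)|\geq1-\frac{8K}{r|\nu|}>0.$$
This proves $(i)$.

By $(i)$, the tangency points with $\im k\in D_N$ form a compact analytic subset of $\C^2/\Gamma^*\cong(\C\setminus\{0\})^2$, and hence a finite set. By compactness and Rouch\'e's theorem, their total multiplicity is locally constant in $W$. It remains to compute it for $W=0$.

We have $\Sigma_0=\{\zeta\in\Gamma^*\}\cup\{\bar\omega\in\Gamma^*\}$. At a point $(\zeta_0,\omega_0)$ in only one of these two sets, a local determinant is $\zeta-\zeta_0$ or $\omega-\omega_0$, and $\partial_ef\neq0$. At a point in both sets, which we call a \emph{double point}, a local determinant is $(\zeta-\zeta_0)(\omega-\omega_0)$, and the multiplicity is two. Modulo $\Gamma^*$, there is exactly one double point for each $\nu\in\Gamma^*$. Thus $(2N+1)^2$ of them lie over $D_N$.
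\end{proof}

\section{The flux of real Floquet solutions}\label{s:flux}

In this section, a \emph{solution} for the potential $W$ is a weak solution of $-\Delta u+Wu=0$ in $\R^2$. Solutions belong to $W^{2,p}_{\rm loc}$ for all $p<\infty$, and in particular to $C^1$. For real $k$, we write $\lambda_1^W(k)$ for the lowest eigenvalue of $H_W(k)$. The hypothesis $E<\max\lambda_1$ becomes
\begin{equation}\label{eq:hyp}
\lambda_1^W(k)>0\quad\text{for some }k\in\R^2.
\end{equation}
We fix a fundamental cell $Q$ of $\Gamma$ and define the \emph{flux}
$$\JJ(u,v):=\int_Q(u\nabla v-v\nabla u).$$

\begin{proposition}\label{prop:flux}
Let $W$ satisfy \eqref{eq:hyp}. Let $u$ and $v$ be linearly independent real solutions such that the column vector $U=(u,v)^t$ satisfies
$$U(x+\gamma)=T(\gamma)U(x)\qquad\text{for all }\gamma\in\Gamma,$$
where each $T(\gamma)$ is a real matrix with determinant one and real eigenvalues.

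Then, $\JJ(u,v)\neq0$.
\end{proposition}

The proof requires two lemmas. The first one is the double Moutard transformation \cite{Mo,AN}, which we verify for the reader's convenience. Let $R$ be the rotation by $\pi/2$, and set
$$[u,v]:=R(u\nabla v-v\nabla u).$$
If $u$ and $v$ are solutions, then $u\nabla v-v\nabla u$ is divergence free, and hence $[u,v]$ is a gradient in $\R^2$.

\begin{lemma}\label{lem:moutard}
Let $u$, $v$, and $\phi$ be solutions for the potential $W$, with $u$ and $v$ real. Assume that
$$\nabla w=[u,v],\qquad\nabla\alpha=[u,\phi],\qquad\nabla\beta=[v,\phi],$$
and that $w$ is real and vanishes nowhere. Then,
$$\widetilde\phi:=\phi-\frac{\alpha v-\beta u}{w}$$
is a solution for the potential $W-2\Delta\log|w|$. In particular, so are $u/w$ and $v/w$.

Moreover, if $\widetilde\phi\equiv0$, then $\alpha/w$ and $\beta/w$ are constant.
\end{lemma}

\begin{proof}
Let $\Phi:=w\widetilde\phi=w\phi-\alpha v+\beta u$ and $j:=R\nabla u\cdot\nabla v$. From the identity $\phi[u,v]-v[u,\phi]+u[v,\phi]=0$ we get
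\begin{equation}\label{eq:gradPhi}
\nabla\Phi=w\nabla\phi-\alpha\nabla v+\beta\nabla u.
\end{equation}
The antisymmetry of $R$ gives
\begin{gather}
\Delta w=-2j,\qquad\nabla w\cdot\nabla u=-ju,\qquad\nabla w\cdot\nabla v=-jv,\label{eq:w}\\
-\nabla\alpha\cdot\nabla v+\nabla\beta\cdot\nabla u=\nabla w\cdot\nabla\phi+2j\phi.\notag
\end{gather}
Taking the divergence of \eqref{eq:gradPhi}, and also its scalar product with $\nabla w$, we find
$$\Delta\Phi=W\Phi+2(\nabla w\cdot\nabla\phi+j\phi),\qquad
\nabla w\cdot\nabla\Phi=w(\nabla w\cdot\nabla\phi+j\phi)-j\Phi.$$
Hence $\Delta\Phi=W\Phi+(2\nabla w\cdot\nabla\Phi-\Phi\Delta w)/w$, and therefore
$$\Delta\frac{\Phi}{w}=\Big(W-2\frac{\Delta w}{w}+2\frac{|\nabla w|^2}{w^2}\Big)\frac{\Phi}{w}.$$
This is the first claim. The choice $\phi=0$, with $\alpha$ and $\beta$ constant, gives the solutions $u/w$ and $v/w$.

If $\Phi\equiv0$, then \eqref{eq:gradPhi} shows that
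$$(\phi,\nabla\phi)=\frac\alpha w\,(v,\nabla v)-\frac\beta w\,(u,\nabla u).$$
Inserting this in $[u,\phi]$ and $[v,\phi]$, we obtain $\nabla\alpha=(\alpha/w)\nabla w$ and $\nabla\beta=(\beta/w)\nabla w$. The last claim follows.
\end{proof}

The second lemma says that the transformed operator has negative spectrum when $w$ is about to vanish. No information on the set where this happens is needed.

\begin{lemma}\label{lem:negative}
Let $S\in C^1(\T)$ be nonconstant, with $\Delta S\in L^\infty(\T)$ and $\min S=0$. For $\epsilon>0$, set $W_\epsilon:=W-2\Delta\log(S+\epsilon)$. Then, for every $k\in\R^2$ there exists $\epsilon>0$ such that $\lambda_1^{W_\epsilon}(k)<0$.
\end{lemma}

\begin{proof}
Assume that $\lambda_1^{W_\epsilon}(k)\geq0$ for all $\epsilon>0$. Take finitely many smooth real functions $\chi_l$ on $\T$, each supported in a small disc, with $\sum_l\chi_l^2=1$. Let $G_\epsilon:=1/(S+\epsilon)$. A function supported in a small disc of $\T$ can be lifted to a $k$-Bloch function without changing its energy. Thus,
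$$0\leq\sum_l\int_\T\big(|\nabla(\chi_lG_\epsilon)|^2+W_\epsilon\chi_l^2G_\epsilon^2\big)
=\int_\T\Big(|\nabla G_\epsilon|^2+\Big(W_\epsilon+\sum_l|\nabla\chi_l|^2\Big)G_\epsilon^2\Big).$$
Now, $W_\epsilon=W+2\Delta\log G_\epsilon$ and $2\int_\T G_\epsilon^2\Delta\log G_\epsilon=-4\int_\T|\nabla G_\epsilon|^2$. We deduce that
\begin{equation}\label{eq:reverse}
3\int_\T|\nabla G_\epsilon|^2\leq C\int_\T G_\epsilon^2,
\end{equation}
with $C$ independent of $\epsilon$. We let $\epsilon\downarrow0$ and distinguish two cases.

Suppose that $\{S=0\}$ has measure zero. Since $S$ is Lipschitz and vanishes somewhere, $\|G_\epsilon\|_{L^2}\to\infty$. Hence $G_\epsilon/\|G_\epsilon\|_{L^2}\to0$ almost everywhere. But these functions have norm one and, by \eqref{eq:reverse} and Rellich's theorem, they are precompact in $L^2(\T)$. This is a contradiction.

Suppose instead that $\{S=0\}$ has positive measure. The functions $\epsilon G_\epsilon$ take values in $(0,1]$, converge to the characteristic function of this set, and are bounded in $H^1(\T)$ by \eqref{eq:reverse}. A characteristic function in $H^1(\T)$ is constant. Thus $S\equiv0$, which is again a contradiction.
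\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
The set where $\lambda_1^W>0$ is open. We fix a point $k$ in it which is not a half-period, and $\gamma_0\in\Gamma$ with $e^{ik\cdot\gamma_0}\notin\R$. Since $u$ and $v$ are independent, the matrices $\rho(\gamma):=e^{ik\cdot\gamma}T(\gamma)$ commute. Since $T(\gamma_0)$ has real eigenvalues,
\begin{equation}\label{eq:nonres}
\rho(\gamma_0)-I\quad\text{is invertible.}
\end{equation}

Assume that $\JJ(u,v)=0$. The field $[u,v]$ is periodic, because $\det T(\gamma)=1$, and it has zero average. Hence $[u,v]=\nabla S$ for a periodic function $S$, which we normalize by $\min S=0$. Its Laplacian is bounded, as in \eqref{eq:w}. Moreover, $S$ is not constant. Otherwise $v/u$ would be constant in some disc where $u\neq0$, and unique continuation would make $u$ and $v$ dependent.

Let $w:=S+\epsilon$, and let $W_\epsilon$ be as in Lemma~\ref{lem:negative}. The potential $W_\epsilon\in L^\infty(\T)$ depends continuously on $\epsilon>0$ and tends to $W$ as $\epsilon\to\infty$. Thus, $\lambda_1^{W_\epsilon}(k)$ is continuous in $\epsilon$, positive for $\epsilon$ large, and negative for some $\epsilon$. We fix a value of $\epsilon$ where it vanishes, and a $k$-Bloch solution $\phi\not\equiv0$ for the potential $W_\epsilon$.

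We now transform $\phi$ back. By Lemma~\ref{lem:moutard}, $\hat u:=u/w$ and $\hat v:=v/w$ are solutions for $W_\epsilon$, and they transform under translations by the same matrices $T(\gamma)$. With $\hat w:=-1/w$ we have
$$[\hat u,\hat v]=\nabla\hat w\qquad\text{and}\qquad W_\epsilon-2\Delta\log|\hat w|=W.$$
Choose $Y=(\alpha,\beta)^t$ with $\nabla\alpha=[\hat u,\phi]$ and $\nabla\beta=[\hat v,\phi]$. Then,
$$Y(x+\gamma)=\rho(\gamma)Y(x)+a(\gamma)$$
for some constant vectors $a(\gamma)$. By \eqref{eq:nonres}, after adding a constant vector to $Y$ we may assume that $a(\gamma_0)=0$. Computing $Y(x+\gamma+\gamma_0)$ in the two possible orders gives $\rho(\gamma_0)a(\gamma)=a(\gamma)$. Hence $a(\gamma)=0$ for all $\gamma$.

Since $\det T(\gamma)=1$, the determinant $\alpha\hat v-\beta\hat u$ is now a $k$-Bloch function. By Lemma~\ref{lem:moutard},
$$\phi-\frac{\alpha\hat v-\beta\hat u}{\hat w}$$
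is a $k$-Bloch solution for the potential $W$. It must vanish identically, because $\lambda_1^W(k)>0$. The last part of Lemma~\ref{lem:moutard} shows that $Y/\hat w$ is a constant vector. This vector is fixed by $\rho(\gamma_0)$, and thus it is zero. We conclude that $\phi\equiv0$, a contradiction.
\end{proof}

\section{The real ovals}\label{s:ovals}

The quasimomenta whose multipliers $e^{ik\cdot\gamma}$ are all real form the closed set
$$\RR:=\{k\in\C^2/\Gamma^*:\ \re k\text{ is a half-period}\},$$
which is a disjoint union of four planes. On the plane $k=b+i\kappa$, with $\kappa\in\R^2$, the operator $H_W(k)$ is conjugate by $e^{ib\cdot x}$ to
$$L(\kappa):=-(\nabla-\kappa)\cdot(\nabla-\kappa)+W$$
acting on $b$-Bloch functions. Since $e^{ib\cdot\gamma}=\pm1$, this is a real operator, and $L(\kappa)^*=L(-\kappa)$. We may therefore choose the Schur complement $M$ and the local determinant $f$ to be real for real $\kappa$. In particular, every point of $\Sigma_W\cap\RR$ is an $e$-tangency point for some $e\in\Sph^1$.

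For real $b$-Bloch functions $\varphi$ and $\psi$, an integration by parts gives
\begin{equation}\label{eq:derivative}
\big\langle\nabla_\kappa L(\kappa)\varphi,\psi\big\rangle
=2\int_Q\psi\,(\nabla-\kappa)\varphi
=\JJ\big(e^{\kappa\cdot x}\psi,\,e^{-\kappa\cdot x}\varphi\big).
\end{equation}
Through this identity, Proposition~\ref{prop:flux} controls the singularities of $\Sigma_W\cap\RR$.

\begin{lemma}\label{lem:local}
Let $W$ satisfy \eqref{eq:hyp}, let $b$ be a half-period, and let $b+i\kappa_0\in\Sigma_W$.
\begin{itemize}
\item[$(i)$] If $\kappa_0\neq0$, then either $\nabla_\kappa f(\kappa_0)\neq0$, or $\kappa_0$ is a critical point of $f$ with definite Hessian. In both cases, for every real potential close enough to $W$, the local determinant still has a real zero near $\kappa_0$.
\item[$(ii)$] If $\kappa_0=0$ and $\ker L(0)$ has dimension one, then $0$ is a nondegenerate critical point of $f$.
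\end{itemize}
\end{lemma}

\begin{proof}
We start with $(i)$. Let $Z$ and $Z^*$ be the real kernels of $L(\kappa_0)$ and $L(-\kappa_0)$. They have the same dimension $m$. We use them to define $M$, and set $P_l:=\partial_{\kappa_l}M(\kappa_0):Z\to Z^*$.

If $\varphi\in Z$ and $\psi\in Z^*$ are nonzero, then $e^{\kappa_0\cdot x}\psi$ and $e^{-\kappa_0\cdot x}\varphi$ are real solutions with real reciprocal multipliers. They are independent, since $\kappa_0\neq0$. By Proposition~\ref{prop:flux} and \eqref{eq:derivative},
$$\big(\langle P_1\varphi,\psi\rangle,\langle P_2\varphi,\psi\rangle\big)\neq0.$$
In other words, $P_1\varphi$ and $P_2\varphi$ span $Z^*$ for every nonzero $\varphi\in Z$. Hence $m\leq2$.

If $m=1$, this says that $\nabla_\kappa f(\kappa_0)\neq0$, and the zero persists by the implicit function theorem. If $m=2$, it says that $\eta_1P_1+\eta_2P_2$ is invertible for every $\eta\in\R^2\setminus\{0\}$. Since
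$$f(\kappa_0+\eta)=\det(\eta_1P_1+\eta_2P_2)+O(|\eta|^3),$$
the Hessian is definite. In addition, for a fixed $\varphi\neq0$, the map $\kappa\mapsto M(\kappa)\varphi\in Z^*$ vanishes at $\kappa_0$ and has invertible differential there. This zero persists when the potential is perturbed, and $\det M$ vanishes at it.

We turn to $(ii)$. For small $\kappa$, let $\lambda(\kappa)$ be the simple eigenvalue of $L(\kappa)$ close to zero, and $\varphi_\kappa$ a real eigenfunction depending analytically on $\kappa$. The function $\lambda$ is a real local determinant. It is even, since $L(-\kappa)=L(\kappa)^*$, and thus $\nabla\lambda(0)=0$. Set $u_\kappa:=e^{-\kappa\cdot x}\varphi_\kappa$. Then $(-\Delta+W)u_\kappa=\lambda(\kappa)u_\kappa$ and, by first order perturbation theory and \eqref{eq:derivative},
\begin{equation}\label{eq:FH}
\langle\varphi_\kappa,\varphi_{-\kappa}\rangle\,\nabla\lambda(\kappa)=\JJ(u_{-\kappa},u_\kappa).
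\end{equation}
Given $\eta\in\R^2\setminus\{0\}$, let $u:=u_0$ and let $v$ be the derivative of $u_\kappa$ at $\kappa=0$ in the direction $\eta$. Both are real solutions, and
$$u(x+\gamma)=e^{ib\cdot\gamma}u(x),\qquad
v(x+\gamma)=e^{ib\cdot\gamma}\big(v(x)-(\eta\cdot\gamma)u(x)\big).$$
Hence they are independent, and Proposition~\ref{prop:flux} applies to them. Differentiating \eqref{eq:FH}, we conclude that
$$\|\varphi_0\|^2\,D^2\lambda(0)\eta=2\JJ(u,v)\neq0.\qedhere$$
\end{proof}

We can now follow the ovals along a deformation of the potential.

\begin{proposition}\label{prop:ovals}
Let $E<\max\lambda_1$. Assume that, for each half-period $b$, the eigenvalues $\lambda_j(b)$ below $E$ are simple and none of the $\lambda_j(b)$ equals $E$. Then, for $N$ large enough, the set
$$X:=\Sigma_{V-E}\cap\RR\cap\{\im k\in D_N\}$$
has at least $(2N+1)^2-n(E)$ connected components. Each of them is either a smooth closed curve or a single point at which $df=0$.
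\end{proposition}

\begin{proof}
Choose $C$ with $V+C\geq1$ and $-C<E$. We join the zero potential to $V-E$ by a path with two legs,
$$W=t(V+C),\quad0\leq t\leq1,\qquad\text{and then}\qquad W=V-s,\quad-C\leq s\leq E.$$
All these potentials satisfy \eqref{eq:hyp}. Take $N$ as in Proposition~\ref{prop:total}, with $K$ a bound for their norms, and let $X_W:=\Sigma_W\cap\RR\cap\{\im k\in D_N\}$. Every point of $\Sigma_W\cap\RR$ is a tangency point for some direction. Hence, by Proposition~\ref{prop:total}~$(i)$, the sets $X_W$ are compact and never reach $\partial D_N$.

At the start, $X_0$ is the set of the $(2N+1)^2$ double points of $\Sigma_0$. Indeed, $k\in\RR$ means that $\zeta+\bar\omega\in\Gamma^*$. This holds at double points and, when it holds, the conditions $\zeta\in\Gamma^*$ and $\bar\omega\in\Gamma^*$ are equivalent.

\medskip
\noindent\underline{\emph{Potentials for which $X_W$ contains no half-period}:}
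\smallskip

By Lemma~\ref{lem:local}~$(i)$ and compactness, $X_W$ is a finite disjoint union of regular closed curves and of points where $f$ has a definite Hessian. Let $W'$ be a nearby potential on the path. Then $X_{W'}$ is contained in a small neighborhood of $X_W$. Near each closed curve, $X_{W'}$ is a single closed curve, by the implicit function theorem. In a small disc around each isolated point, the new local determinant is, up to sign, strictly convex and positive on the boundary. Its zero set is not empty, by Lemma~\ref{lem:local}~$(i)$, and hence it is a point or a convex closed curve. Thus, the number of components is locally constant.

\medskip
\noindent\underline{\emph{The first leg}:}
\smallskip

For $t>0$ the potential is positive, and $X_W$ contains no half-period. For $t=0$, the previous argument applies near all the double points except $k=0$. Near $k=0$, a local determinant is the eigenvalue $\lambda(\kappa,t)$, which satisfies $\lambda(\kappa,0)=-|\kappa|^2$ and $\lambda(0,t)>0$ for $t>0$. Its zero set is therefore one closed curve for small $t>0$. Hence there are $(2N+1)^2$ components along the whole first leg.

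\medskip
\noindent\underline{\emph{The second leg}:}
\smallskip

We treat each of the four planes of $\RR$ separately. The half-period $b$ belongs to $X_{V-s}$ only when $s=\lambda_j(b)$ for some $j$. Near such a value, a local determinant at $b$ is $\lambda_j(b+i\kappa)-s$. By Lemma~\ref{lem:local}~$(ii)$, the function $\lambda_j(b+i\kappa)$ has a nondegenerate critical point at $\kappa=0$. By the Morse lemma, when $s$ crosses $\lambda_j(b)$, either a small oval appears or disappears, or two arcs are reconnected at a saddle. Away from $b$, the local analysis of the first step applies without change. Thus, the numbers of components before and after the crossing differ by at most one.

There are $n(E)$ crossings in total, and none of them occurs at $s=E$. The result follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:convex} and \ref{thm:count} and of Corollary~\ref{cor:div}}\label{s:proofs}

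\begin{proof}[Proof of Theorem~\ref{thm:count}]
We show that the $e$-tangency points of $\Sigma_{V-E}$ outside $\RR$ have total multiplicity at most $2n(E)$. This is enough, since the only real quasimomenta in $\RR$ are the half-periods.

Assume first that the hypotheses of Proposition~\ref{prop:ovals} hold. A smooth closed curve in $X$ is tangent to $e$ at two points at least, namely, where the linear function $\kappa\mapsto(Re)\cdot\kappa$ attains its maximum and its minimum. A point where $df=0$ is an $e$-tangency point of multiplicity at least two. Hence each component of $X$ carries multiplicity at least two. By Proposition~\ref{prop:total}~$(ii)$, the tangency points over $D_N$ which are not in $\RR$ have total multiplicity at most
$$2(2N+1)^2-2\big((2N+1)^2-n(E)\big)=2n(E).$$
This holds for all large $N$, which proves the claim in this case.

In general, we approximate. First take $E'<E$ close to $E$ and different from all the $\lambda_j(b)$. Next, we split the multiple eigenvalues below $E'$. Such an eigenvalue has two real orthonormal eigenfunctions $\varphi_1$ and $\varphi_2$ with $\varphi_1\varphi_2\not\equiv0$ (if the product vanishes, replace them by $(\varphi_1\pm\varphi_2)/\sqrt2$). The function $\varphi_1\varphi_2$ is bounded and periodic. The matrix of multiplication by it on the eigenspace has the nonzero off-diagonal entry $\int_Q\varphi_1^2\varphi_2^2$, and thus it is not scalar. Therefore, adding a small multiple of $\varphi_1\varphi_2$ to $V$ splits the eigenvalue.

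After finitely many such steps we obtain a pair $(V',E')$, arbitrarily close to $(V,E)$, which satisfies the hypotheses of Proposition~\ref{prop:ovals} and has at most $n(E)$ periodic and antiperiodic eigenvalues below $E'$.

Now take any finite collection of $e$-tangency points of $\Sigma_{V-E}$ outside $\RR$. They are isolated, by Proposition~\ref{prop:total}, and $\RR$ is closed. By Rouch\'e's theorem, they give rise to tangency points of $\Sigma_{V'-E'}$ outside $\RR$ with the same total multiplicity. Hence this multiplicity is at most $2n(E)$.
\end{proof}

To deduce Theorem~\ref{thm:convex}, we need to locate the second periodic eigenvalue.

\begin{lemma}\label{lem:second}
We have $\lambda_2(0)\geq E_*$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a real periodic eigenfunction with eigenvalue $\lambda_2(0)$. It changes sign, and thus it has two disjoint nodal domains in $\T$. Two closed curves in $\T$ with linearly independent classes in $\Gamma$ must intersect. Hence, for one of the two domains, say $\mathcal N$, the classes of all the closed curves in $\mathcal N$ lie in $\Z\gamma_1$ for some primitive vector $\gamma_1\in\Gamma$.

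Complete $\gamma_1$ to a basis $\gamma_1,\gamma_2$, and let $b\neq0$ be the half-period with $e^{ib\cdot\gamma_1}=1$ and $e^{ib\cdot\gamma_2}=-1$. Let $\widetilde{\mathcal N}$ be a component of the preimage of $\mathcal N$ in $\R^2$. Its stabilizer in $\Gamma$ is contained in $\Z\gamma_1$. Therefore, the function equal to $e^{ib\cdot\gamma}\varphi$ on each $\widetilde{\mathcal N}+\gamma$, and to zero elsewhere, is well defined. It is a Lipschitz $b$-Bloch function with Rayleigh quotient $\lambda_2(0)$. Thus $E_*\leq\lambda_1(b)\leq\lambda_2(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
By Lemma~\ref{lem:second}, $n(E)=1$ and $F_E$ contains no half-period. Since $E<E_*\leq\max\lambda_1$, Theorem~\ref{thm:count} shows that, for every $e$, the $e$-tangency points of $F_E$ have total multiplicity at most two.

Every $k\in F_E$ is an $e$-tangency point for some $e$. So is $-k$, which is a different point of $\R^2/\Gamma^*$. Hence both have multiplicity one. It follows that every point of $F_E$ is regular and has nonzero curvature. In particular, $F_E$ is a finite disjoint union of analytic simple closed curves.

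On each of these curves, the unit normal $\nabla\lambda_j/|\nabla\lambda_j|$ is a local diffeomorphism into $\Sph^1$, and thus a covering. A covering with $d$ sheets gives $2d$ tangency points for each direction. Moreover, $\{\lambda_1=E\}$ is not empty, because $\lambda_1-E$ changes sign. We conclude that $F_E$ is connected and that its normal map is a diffeomorphism onto $\Sph^1$.

The sets $\{\lambda_j=E\}$ are closed and pairwise disjoint, and only finitely many of them are nonempty. Since $F_E$ is connected, $F_E=\{\lambda_1=E\}$ and $\lambda_2$ never takes the value $E$. As $\lambda_2(0)>E$, we have $\lambda_2>E$ everywhere. This proves $(a)$ and $(c)$.

The simple closed curve $F_E$ separates the torus $\R^2/\Gamma^*$. Hence it bounds a disc, which is either $\{\lambda_1<E\}$ or $\{\lambda_1>E\}$. The lifts of this disc to $\R^2$ are bounded, have disjoint closures, and are permuted by $k\mapsto-k$. They are convex, since their boundaries are simple closed curves of nonvanishing curvature.

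If a lift contains a point of $\frac12\Gamma^*$, then it is symmetric about that point. A bounded set has at most one center of symmetry, and thus the disc contains at most one half-period. But $\{\lambda_1>E\}$ contains three. Therefore the disc is $\{\lambda_1<E\}$, and $(b)$ holds with $\Omega_E$ the lift containing the origin.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:div}]
By the uniformization theorem, the torus $\T$ with the metric $A^{-1}$ is conformally equivalent to a flat torus. Thus, there are a smooth diffeomorphism $\Psi$ of $\R^2$ and an invertible matrix $B$, with $\Psi(x+\gamma)=\Psi(x)+B\gamma$ for $\gamma\in\Gamma$, such that in the variable $y=\Psi(x)$ we have
$$\int\big(A\nabla u\cdot\nabla\bar u+(V-E\varrho)|u|^2\big)\,dx=\int\big(a|\nabla u|^2+q|u|^2\big)\,dy.$$
Here the integrals are over one cell, $a$ is smooth and positive, $q$ is bounded, and both are $B\Gamma$-periodic. The substitution $u=a^{-1/2}\phi$ turns the right-hand side into the quadratic form of $-\Delta+W$, where
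$$W:=\frac qa+\frac{\Delta\sqrt a}{\sqrt a}.$$
It also turns $k$-Bloch functions into $B^{-t}k$-Bloch functions. Therefore, $\lambda_1(k)-E$ and $\lambda_1^W(B^{-t}k)$ have the same sign for every $k$. The linear map $B^{-t}$ preserves half-periods, convexity, and nonvanishing curvature. The claim follows from Theorem~\ref{thm:convex} applied to $W$ at energy zero.
\end{proof}

\appendix

\section{On the optimality of the results}\label{app}

We first check that the bound of Theorem~\ref{thm:count} is attained. For $V=0$,
$$n(E)=\#\{g\in\Gamma^*:\ |g|<2\sqrt E\},$$
and $F_E$ is the projection of the circle $|k|=\sqrt E$. For each $g\neq0$ with $|g|<2\sqrt E$, two points of this circle also satisfy $|k+g|=\sqrt E$. For generic $E>0$, these $2(n(E)-1)$ points are distinct and are identified in pairs in the torus. Hence $F_E$ has $n(E)-1$ transversal self-intersections, each of multiplicity two for generic $e$. Together with the two tangents of the circle, this gives $2n(E)$.

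Next, we show that inflection points can appear right above $E_*$. Let $\Gamma=\Z^2$ and $V(x)=V_1(x_1)$, and denote by $\mu$ the first band function of $-d^2/dx_1^2+V_1$. Choose $V_1$ so that the first gap is open and $\mu(\pi)-\mu(0)<\pi^2$, for instance a high periodic barrier. Then $E_*=\mu(\pi)$. For $E$ slightly larger, $F_E$ consists of the two graphs
$$k_2=\pm\sqrt{E-\mu(k_1)}.$$
Being graphs of smooth periodic functions, they have inflection points.

Finally, Theorem~\ref{thm:convex} is not a consequence of positivity properties alone. The function
$$\lambda(k)=2-\cos k_1-\cos k_2+\tfrac18(1-\cos3k_1)$$
is the band function of a graph Laplacian on $\Z^2$ with positive weights, some of whose bonds cross. Its smallest value at a nonzero half-period is $2$. At $k=(\pi/3,\pi/2)$ we have $\lambda=7/4$, $\partial_2\lambda=1$, and $D^2\lambda=\operatorname{diag}(-5/8,0)$. Thus, the second derivative of $\lambda$ along the tangent to the level curve is negative there, and the components of $\{\lambda<7/4\}$ are not all convex.

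\end{document}
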